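\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Bo}{\mathrm{Bo}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\hH}{\widehat{\mathrm{H}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\gS}{\nabla_{\Ss}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\vdiv}{div}

\newtheorem{Theorem}{Theorem}[section]
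\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Stability of the Hadamard--Rybczy\'nski drop]{Nonlinear stability and stability threshold for the Hadamard--Rybczy\'nski drop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional quasistationary Stokes flow of a viscous drop, which moves under gravity through an unbounded fluid, is considered in the presence of surface tension.
Using potential theory, the problem is reduced to a nonlocal parabolic equation for the shape of the drop.
It is proven that the translating sphere of Hadamard and Rybczy\'nski is nonlinearly exponentially stable for every viscosity ratio and every Bond number $\Bo$, with no symmetry imposed on the perturbation.
Moreover, the stability threshold for $\Bo\to\infty$ is determined up to a logarithm: perturbations smaller than a constant times $\Bo^{-3}(\ln\Bo)^{-1/2}$ remain small in $\rC^1$ and decay, while a fixed smooth perturbation with amplitude $\Bo^{-3}$ develops slopes of order one.
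\end{abstract}

\maketitle

\section{Introduction}

We study a viscous drop that settles or rises in a second, unbounded viscous fluid. If inertia is neglected, its motion is governed by the system
\begin{equation}\label{eq:STOKES}
\left.
\begin{array}{rcll}
\mu^\pm\Delta u-\nabla p&=&0&\text{in $\Omega^\pm(t)$,}\\
\vdiv u&=&0&\text{in $\Omega^\pm(t)$,}\\
{}[u]&=&0&\text{on $\Gamma(t)$,}\\
{}[T_\mu(u,p)]n&=&(\sigma H-\Theta\,x\cdot e)n&\text{on $\Gamma(t)$,}\\
(u,p)(x)&\to&0&\text{for $|x|\to\infty$,}\\
V_n&=&u\cdot n&\text{on $\Gamma(t)$}
\end{array}\right\}
\end{equation}
for $t>0$. The drop occupies the bounded domain $\Omega^-(t)\subset\RR^3$ with boundary $\Gamma(t)$ and exterior $\Omega^+(t)$.
We write $n$ for the outer unit normal, $H$ for the sum of the principal curvatures (positive for a ball), and $V_n$ for the normal velocity of $\Gamma(t)$.
The viscosity $\mu$ equals $\mu^\pm>0$ in $\Omega^\pm(t)$, the stress is $T_\mu(u,p):=2\mu Du-pI$ with $Du:=(\nabla u+\nabla u^\top)/2$, and $[\,\cdot\,]$ is the outer trace minus the inner trace.
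The constant $\sigma>0$ is the surface tension, $\Theta\geq0$ is the absolute density difference times the gravitational acceleration, and the unit vector $e$ points in the direction of the net force on the drop.

The volume $4\pi R^3/3$ of the drop is conserved, and $\Bo:=\Theta R^2/\sigma$ is the Bond number. We choose the units such that
\[
R=1,\qquad \mu^-=\beta,\qquad \mu^+=1-\beta,\qquad \sigma=\ve:=\frac{1}{1+\Bo},\qquad \Theta=\theta:=1-\ve,
\]
which leaves two parameters, $\beta\in(0,1)$ and $\ve\in(0,1]$. Let $\BB$ be the unit ball and $\Ss:=\partial\BB$, and set $\omega_3:=\omega\cdot e$ for $\omega\in\Ss$.
Hadamard \cite{Ha11} and Rybczy\'nski \cite{Ry11} discovered in 1911 that a ball which translates with velocity $\theta Ue$ solves \eqref{eq:STOKES} for every $\sigma$. For $\Omega^-=\BB$ the velocity field is $\theta u_0$, where
\begin{equation}\label{eq:HR}
u_0=Ue-c\,\gS\omega_3\quad\text{on $\Ss$},\qquad U:=\frac{2}{3(2+\beta)(1-\beta)},\qquad c:=\frac{1}{3(2+\beta)}.
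\end{equation}

The stability of this solution is a classical question in the theory of slow viscous flow.
Kojima, Hinch, and Acrivos \cite{KHA84} derived the recursion for the Legendre coefficients of an infinitesimal axisymmetric disturbance. They found instability for $\sigma=0$, and their modal analysis predicts stability for every $\sigma>0$.
The simulations in \cite{KL89,Po90} show, however, that a finite disturbance may grow into a tail or a cavity at the rear of the drop, and that the critical amplitude decreases as $\Bo$ increases.
In \cite{GZG16} this behavior was related numerically to transient growth. Two problems arise: to prove nonlinear stability at arbitrary Bond number, and to find how the admissible size of the perturbations scales with $\Bo$.
We are not aware of a previous solution to either of them.

Without gravity, the exponential stability of balls is proven in \cite{GP97} for one phase and in \cite{PS16} for two phases in a container. With gravity and surface tension, the stability of flat periodic interfaces in the plane was settled by B\"ohme and Matioc \cite{BM24}. In these problems the fluids are at rest in the equilibrium state.
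For the Navier--Stokes equations, steadily falling drops have been constructed under smallness conditions in \cite{Be81,So99,EKS23}.

When $\sigma=0$, the settling drop and its instability are investigated in \cite{Me21,BoMe24}; for the growth of unstably stratified planar interfaces see \cite{GGHSY26}.
The closest nonlinear stability results for translating shapes concern planar bubbles governed by Darcy's law \cite{YT11,GGPS23}.

In this paper we solve the first problem, and the second one up to a factor $(\ln\Bo)^{1/2}$. The interface is written as
\begin{equation}\label{eq:par}
\Gamma(t)=\{\xi(t)+\rho(t,\omega)\omega:\omega\in\Ss\},\qquad \rho:=(1+3f)^{1/3}.
\end{equation}
Let $\Pi_\ell$ be the orthogonal projection onto the spherical harmonics of degree $\ell$, let $f_\ell:=\Pi_\ell f$, and let $\Pi:=\sum_{\ell\geq2}\Pi_\ell$. We use the norm $\|f\|_s^2:=\sum(1+\ell)^{2s}\|f_\ell\|_{\rL^2}^2$ on $\rH^s(\Ss)$ and set $\hH^s:=\Pi\rH^s(\Ss)$.
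The condition $\Pi_0f=0$ expresses that the volume is $4\pi/3$, and $\Pi_1f=0$ means that $\xi$ minimizes $\int_{\Omega^-}|x-\xi|\,\mathrm{d}x$. It is thus no restriction to assume $f=\Pi f$.
By a solution on $[0,T]$ we mean a pair $(f,\xi)$ with $\xi\in\rH^1((0,T),\RR^3)$ and
\[
f\in\rH^1((0,T),\hH^{5/2})\cap\rL^2((0,T),\hH^{7/2})\subset\rC([0,T],\hH^3),
\]
such that \eqref{eq:STOKES} holds for almost all $t$ with $(\nabla u,p)\in\rH^2(\RR^3\setminus\Gamma(t))$. We always take $\xi(0)=0$ and denote the initial datum by $f^0:=f(0)$.

Our general outline is that of \cite{BM24}. We solve the problem at a fixed time, obtain a nonlocal parabolic equation for $f$ alone, and deduce stability from its explicit linearization.
In \cite{BM24} the linearization is a Fourier multiplier. Here the flow \eqref{eq:HR} along the interface contributes a transport operator, which has the same order as the capillary term and is $\Bo$ times larger.
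We show that the gravitational part of the linearization is exactly skew-symmetric for a scalar product equivalent to that of $\rH^{-1}(\Ss)$. We then estimate the nonlinearity uniformly in $\Bo$, in norms adapted to the length $\ve$.

Our first main result is the following theorem, in which
\[
\gamma_2:=\frac{40}{(16+3\beta)(3-\beta)}\qquad\text{and}\qquad L_\ve:=(1+|\ln\ve|)^{1/2}.
\]

\begin{Theorem}[Stability]\label{T1}
Let $\beta\in(0,1)$ and $\vartheta\in(0,\gamma_2)$. There are constants $\delta_0,M>0$, depending only on $\beta$ and $\vartheta$, such that the following holds for every $\ve\in(0,1]$ and every $f^0\in\hH^3$ with
\[
m_0:=\|f^0\|_{-1}+\ve^4\|f^0\|_3\leq\delta_0\,\ve^3/L_\ve.
\]
\begin{itemize}
\item[(i)] Problem \eqref{eq:STOKES} has a unique solution $(f,\xi)$ with $f(0)=f^0$, and it is global.
\item[(ii)] For all $t\geq0$ we have $\|f(t)\|_{-1}+\ve^4\|f(t)\|_3+\ve^3\|f(t)\|_{\rC^1}\leq Me^{-\vartheta\ve t}m_0$.
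\item[(iii)] The vector $\xi(t)-t\theta Ue$ converges exponentially fast as $t\to\infty$.
\end{itemize}
\end{Theorem}

The number $\ve\gamma_2$ is the relaxation rate of the slowest mode of the same drop without gravity. Hence gravity never makes the asymptotic decay slower, although it amplifies slopes temporarily.
The mechanism is as follows. The flow \eqref{eq:HR} sweeps a disturbance into the rear stagnation point $-e$. When its width has shrunk to $h$, its height has grown by a factor $h^{-2}$ and its slope by a factor $h^{-3}$. Surface tension intervenes only when $h$ is comparable to $\ve$.
Our second main result shows that this amplification occurs in the nonlinear problem, so that the power $\ve^3$ in Theorem~\ref{T1} is optimal.

\begin{Theorem}[Amplification]\label{T2}
Let $\beta\in(0,1)$. There are an axisymmetric function $\phi\in\rC^\infty(\Ss)\cap\hH^3$ and constants $\delta_1,\ve_1,M>0$ with the following property. For $\ve\in(0,\ve_1]$ and $\delta\in(0,\delta_1]$, the solution with $f^0=\delta\ve^3\phi$ exists up to a time $t_*\leq M|\ln\ve|$ at which
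\[
\|\gS f(t_*)\|_\infty\geq\delta/M\qquad\text{and}\qquad\|f(t_*)\|_\infty\leq M\delta\ve.
\]
\end{Theorem}

The two theorems immediately give a threshold result, in the spirit of those known for Couette flow \cite{BGM17}.

\begin{Corollary}\label{Cor}
Fix $\beta\in(0,1)$ and a sufficiently small $\delta>0$. Let $r(\Bo)$ be the supremum of all $r$ such that each $f^0\in\hH^3$ with $\|f^0\|_3\leq r$ yields a global solution with $\sup_t\|\gS f(t)\|_\infty<\delta$ and $f(t)\to0$ in $\hH^3$. Then there is $C\geq1$ such that, for all large $\Bo$,
\[
C^{-1}\Bo^{-3}(\ln\Bo)^{-1/2}\leq r(\Bo)\leq C\,\Bo^{-3}.
\]
\end{Corollary}

We do not know whether the logarithm is needed. Also, the upper bound concerns the exit from a fixed $\rC^1$-neighborhood of the spheres; we do not prove that the drop subsequently breaks up.

\medskip
\noindent Outline: Section~\ref{S2} treats the fixed time problem. In Section~\ref{S31} we derive the evolution equation, whose linearization is computed in Section~\ref{S32} and analyzed in Section~\ref{S33}. The main results are proven in Section~\ref{S34}. Appendix~\ref{SA} collects explicit flows around the sphere, and Appendix~\ref{SB} contains the estimates for the nonlinearity.

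\section{The fixed time problem}\label{S2}

In this section we solve \eqref{eq:STOKES}$_1$--\eqref{eq:STOKES}$_5$ for a given interface \eqref{eq:par}. We may take $\xi=0$, because a translation only adds a constant to the inner pressure.
Throughout the paper $\beta$ is fixed, and \emph{all constants are independent of $\ve\in(0,1]$}.

For functions $f$ on $\Ss$ and $F$ on $\RR^3\setminus\Ss$ we define
\[
|f|_s:=\ve^{s-2}\|f\|_s,\qquad |f|_{a,b}:=|f|_a+|f|_b,\qquad \tn{F}_j:=\sum_{i=0}^j\ve^{i-3/2}\|F\|_{\rH^i(\RR^3\setminus\Ss)}.
\]
By interpolation, $|f|_{(1-\tau)a+\tau b}\leq|f|_a^{1-\tau}|f|_b^\tau$ for $\tau\in[0,1]$. Extending $F$ and $G$ from either side of $\Ss$ to $\RR^3$ and rescaling $x$ by $\ve$, we obtain from Sobolev's inequalities
\begin{equation}\label{eq:alg}
\|F\|_\infty\leq C\tn{F}_2,\qquad \tn{FG}_j\leq C\tn{F}_2\tn{G}_j,\quad j=0,1,2.
\end{equation}
Agmon's inequality on $\Ss$ and the trace theorem give
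\begin{equation}\label{eq:agm}
\|f\|_\infty\leq C\|f\|_{1/2}^{1/2}\|f\|_{3/2}^{1/2}\leq C\ve|f|_{1/2,3/2},\qquad \big|v|_\Ss\big|_{1/2,j+1/2}\leq C\tn{\nabla v}_j
\end{equation}
for $v\in\dot\rH^1:=\{v\in\rL^6(\RR^3)^3:\nabla v\in\rL^2\}$.

We first introduce the volume potential associated with the spherical interface. Let $\mu=\mu^-$ in $\BB$ and $\mu=\mu^+$ outside. Given square integrable data $(F,h,d)$ supported in $\{|x|\leq2\}$, we denote by $(v,q)=\cS(F,h,d)\in\dot\rH^1\times\rL^2$ the solution to
\begin{equation}\label{eq:S}
\int_{\RR^3}T_\mu(v,q):\nabla z=\int_{\RR^3}(F:\nabla z+h\cdot z)\quad\text{for all $z\in\dot\rH^1$},\qquad \vdiv v=d.
\end{equation}
It exists and is unique by Korn's inequality and the surjectivity of $\vdiv:\dot\rH^1\to\rL^2$. The classical regularity theory for the Stokes transmission problem (see, e.g., \cite[Chapter~8]{PS16}) states that
\begin{equation}\label{eq:reg}
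\|(\nabla v,q)\|_{\rH^j(\RR^3\setminus\Ss)}\leq C\|(F,h,d)\|_{\rH^j(\RR^3\setminus\Ss)},\qquad j=0,1,2.
\end{equation}
Indeed, near $\Ss$ one commutes \eqref{eq:S} with rotations and recovers the radial derivatives from the equations, and elsewhere interior estimates apply. Summing \eqref{eq:reg} with weights, we get the same bound for the norms $\tn{\cdot}_j$.

Given $f\in\rH^{7/2}(\Ss)$, let $\tilde f$ be its harmonic extension to both sides of $\Ss$, multiplied by a fixed cut-off function which equals $1$ near $\Ss$ and is supported in $\{1/2<|x|<2\}$. We set
\[
\sJ:=(\tilde f,\nabla\tilde f),\qquad \Phi(x):=(1+3\tilde f(x))^{1/3}x,\qquad \sx:=|f|_{1/2,5/2},\qquad \sy:=|f|_{1/2,7/2}.
\]
Since $\|\tilde f\|_{\rH^{j+1}(\RR^3\setminus\Ss)}\leq C\|f\|_{j+1/2}$, we have
\begin{equation}\label{eq:J}
\|f\|_{\rC^1}+\tn{\sJ}_2+\tn{\ve\nabla\sJ}_1\leq C\sx,\qquad \tn{\ve\nabla\sJ}_2\leq C\sy.
\end{equation}
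For small $\sx$, the map $\Phi$ is therefore a bi-Lipschitz homeomorphism of $\RR^3$ with $\Phi(\BB)=\Omega^-$. The vector field
\begin{equation}\label{eq:nu}
\nu:=\rho^2\omega-\rho^{-1}\gS f=\rho^2\omega-\tfrac12\gS\rho^2
\end{equation}
on $\Ss$ is the pull-back of $n$, multiplied by the area element.

\begin{Theorem}\label{T:FT}
There is $\delta_2>0$ such that, for $f\in\rH^{7/2}(\Ss)$ with $\sx<\delta_2$, the problem \eqref{eq:STOKES}$_1$--\eqref{eq:STOKES}$_5$ has a unique solution with $(\nabla u,p)\in\rH^2(\RR^3\setminus\Gamma)$. It satisfies
\[
u\circ\Phi=\theta u_0+v,\qquad v=v_1+v_2,
\]
where $v_1$ is linear in $f$, $v_2$ is the velocity of a potential $\cS\cR$, and
\begin{equation}\label{eq:FT}
\tn{\nabla v}_1\leq C\sx,\qquad\tn{\nabla v}_2\leq C\sy,\qquad\tn{\cR}_2\leq C\sx\sy,\qquad\|\cR\|_{\rL^1}\leq C\ve^3\sx^2.
\end{equation}
The functions $v$ and $\cR$ extend holomorphically to complex-valued $f$ with $\sx<\delta_2$, and \eqref{eq:FT} remains valid.
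\end{Theorem}

\begin{proof}
We begin by writing both forces as volume terms. If $\tilde n$ is an extension of $n$ to $\Omega^-$, then Gauss' theorem for the field $(\vdiv z)\tilde n-(\tilde n\cdot\nabla)z$ gives
\[
\int_\Gamma Hz\cdot n=\int_\Gamma\vdiv_\Gamma z=\int_{\Omega^-}(\vdiv\tilde n\,\vdiv z-\partial_i\tilde n_j\,\partial_jz_i),
\]
with summation over repeated indices. We choose $\tilde n(y)=y+\mathsf n(y)$, where $\mathsf n\circ\Phi$ is obtained from the expression $\nu(\nu\cdot\nu)^{-1/2}-\rho\omega$ on replacing $\omega$, $f$, and $\gS f$ by $x/|x|$, $\tilde f$, and the tangential part of $\nabla\tilde f$.
Thus $\mathsf n\circ\Phi$ is an analytic function of $\sJ$ which vanishes where $\sJ=0$. With $p^*:=p+(\theta\,y\cdot e-2\ve)\mathbf 1_{\Omega^-}$, the problem becomes $\vdiv u=0$ and
\begin{equation}\label{eq:weak}
\int_{\RR^3}T_\mu(u,p^*):\nabla z=\theta\int_{\Omega^-}z\cdot e-\ve\int_{\Omega^-}(\vdiv\mathsf n\,\vdiv z-\partial_i\mathsf n_j\,\partial_jz_i),\qquad z\in\dot\rH^1.
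\end{equation}
Uniqueness follows from Korn's inequality. For $f=0$ the solution is $\theta(u_0,p_0)$, where $(u_0,p_0):=\cS(0,\mathbf 1_\BB e,0)$ is smooth up to $\Ss$ from both sides; see Appendix~\ref{SA}.

We now write $(u,p^*)\circ\Phi=\theta(u_0,p_0)+(v,q)$ and $W:=(\nabla v,q)$, and we change variables in \eqref{eq:weak}. The matrix $\nabla\Phi$ is an analytic function of $\sJ$ which equals $I$ at $\sJ=0$. Hence the result has the form
\begin{equation}\label{eq:fix}
(v,q)=\cS\big[\mathsf M(\sJ)W+\mathsf K(\sJ)+\ve\,\mathsf K'(\sJ)\nabla\sJ\big],\qquad\mathsf M(0)=0,\quad\mathsf K(0)=0.
\end{equation}
The coefficients $\mathsf M,\mathsf K,\mathsf K'$ are analytic in $\sJ$ near $0$ and smooth in $x$ on either side of $\Ss$, uniformly in $\ve$.
The term $\mathsf K$ contains $\theta\mathsf M(\sJ)(\nabla u_0,p_0)$, the force $\theta(\det\nabla\Phi-1)\mathbf 1_\BB e$, and the part of the capillary stress which does not involve $\nabla\sJ$.

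Expanding the coefficients in power series and using \eqref{eq:alg} and \eqref{eq:J}, we find that $\tn{\mathsf M(\sJ)W}_j\leq C\sx\tn{W}_j$ for $j\leq2$. The other two terms in \eqref{eq:fix} are bounded by $C\sx$ in $\tn{\cdot}_1$ and by $C\sy$ in $\tn{\cdot}_2$.
By \eqref{eq:reg}, for small $\delta_2$ equation \eqref{eq:fix} is solved by a Neumann series. This series depends holomorphically on $f$ and satisfies $\tn{W}_1\leq C\sx$ and $\tn{W}_2\leq C\sy$.

Let $v_1$ be the velocity of $\cS[\partial\mathsf K(0)\sJ+\ve\mathsf K'(0)\nabla\sJ]$. Then $v_2=v-v_1$ is generated by
\[
\cR:=\mathsf M(\sJ)W+\big(\mathsf K(\sJ)-\partial\mathsf K(0)\sJ\big)+\ve\big(\mathsf K'(\sJ)-\mathsf K'(0)\big)\nabla\sJ.
\]
Each term is the product of a factor of size $O(\sJ)$ with one of the functions $W$, $\sJ$, $\ve\nabla\sJ$. So \eqref{eq:alg} yields $\tn{\cR}_2\leq C\sx\sy$. These three functions have $\rL^2$-norm at most $C\ve^{3/2}\sx$, which proves the $\rL^1$-bound.
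\end{proof}

\section{The evolution problem}\label{S3}

\subsection{The reformulation of \eqref{eq:STOKES}}\label{S31}
Since $\rho^2\partial_t\rho=\partial_tf$, the kinematic condition \eqref{eq:STOKES}$_6$ reads $\partial_tf=\nu\cdot(u\circ\Phi-\xi')$. We write $\xi'=\theta Ue+V$ and use \eqref{eq:HR} to obtain
\begin{equation}\label{eq:kin}
\partial_tf=\nu\cdot(v-V-\theta c\,\gS\omega_3).
\end{equation}
The right-hand side has mean zero because $\vdiv u=0$. It is annihilated by $\Pi_1$ if and only if
\[
\Big(\int_\Ss\omega\otimes\nu\Big)V=\int_\Ss\omega\,\big(\nu\cdot v+\tfrac12\theta c\,\gS\rho^2\cdot\gS\omega_3\big).
\]
The matrix on the left is $(4\pi/3)I+O(\sx)$. After decreasing $\delta_2$, this relation defines $V=V(f)$. Integrating by parts in the last term, we infer from \eqref{eq:agm} and \eqref{eq:FT} that
\begin{equation}\label{eq:V}
|V(f)|\leq C(\|v\|_{\rL^2(\Ss)}+\|f\|_0)\leq C\ve^{3/2}\sx.
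\end{equation}
We now apply $\Pi$ to \eqref{eq:kin} and note that $\Pi(V\cdot\omega)=0$. As long as $\sx<\delta_2$, problem \eqref{eq:STOKES} is thus equivalent to
\begin{equation}\label{eq:EV}
\frac{\mathrm df}{\mathrm dt}=\cL f+\cN(f),\qquad f(0)=f^0,
\end{equation}
together with the quadrature $\xi'=\theta Ue+V(f)$. Here
\begin{equation}\label{eq:LN}
\begin{gathered}
\cL f:=\Pi\big[\theta c\,\gS\omega_3\cdot\gS f+v_1\cdot\omega\big],\qquad\cN(f):=\Pi\big[v_2\cdot\omega+(\nu-\omega)\cdot b\big],\\
b:=v-V+\theta c(\rho-1)\gS\omega_3.
\end{gathered}
\end{equation}
The following estimates are established in Appendix~\ref{SB}.

\begin{Proposition}\label{P:N}
If $f,g\in\hH^{7/2}$ satisfy $|f|_{1/2,5/2},|g|_{1/2,5/2}<\delta_2/2$, then
\begin{align}
|\cN(f)|_{1/2,5/2}&\leq C|f|_{1/2,5/2}|f|_{1/2,7/2},\label{eq:N1}\\
|\cN(f)|_{-1}&\leq CL_\ve|f|_{1/2,5/2}|f|_{1/2,7/2},\label{eq:N2}\\
|\cN(f)-\cN(g)|_{1/2,5/2}&\leq C\big(|f|_{1/2,5/2}+|g|_{1/2,5/2}\big)|f-g|_{1/2,7/2}\nonumber\\
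&\quad+C\big(|f|_{1/2,7/2}+|g|_{1/2,7/2}\big)|f-g|_{1/2,5/2}.\label{eq:N3}
\end{align}
\end{Proposition}

\subsection{The Fr\'echet derivative}\label{S32}
We next compute the derivative $\cL$ of the right-hand side of \eqref{eq:EV} at $f=0$. For axisymmetric disturbances this linearization goes back to \cite{KHA84}. We derive it for general $f$ from the reciprocal theorem. Set
\begin{gather*}
P_\ell:=2\ell(\ell+2)+3\beta,\qquad Q_\ell:=2\ell^2+1-3\beta,\\
R_\ell:=(6-2\beta)\ell^2+6(1-2\beta)^2\ell+6-22\beta+15\beta^2.
\end{gather*}
These numbers are positive for $\ell\geq1$; in particular $R_\ell\geq4\ell^2-3$.

\begin{Proposition}\label{P:L}
We have $\cL=\ve\,\cC+\theta\,\cG$, where, for $\ell\geq2$,
\begin{equation}\label{eq:CG}
\Pi_\ell\,\cC f=-\gamma_\ell f_\ell,\qquad\Pi_\ell\,\cG f=\Pi_\ell\big[\omega_3(a_\ell f_{\ell+1}-b_\ell f_{\ell-1})\big],
\end{equation}
and
\[
\gamma_\ell:=(2\ell+1)\frac{\ell(\ell+2)}{P_\ell}\,\frac{\ell^2-1}{Q_\ell},\qquad a_\ell:=c\,\ell\Big(1+\frac{3R_\ell}{P_\ell Q_\ell}\Big),\qquad b_\ell:=c\,(\ell+1)\frac{2(\ell^2-4)}{Q_\ell}.
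\]
\end{Proposition}

\begin{proof}
We may assume that $f$ is smooth. The velocity is linear in $(\theta,\ve)$, so the two forces can be treated separately.
Let $Y$ be a spherical harmonic of degree $\ell\geq2$, and let $w$ be the flow generated by the force $Y\omega$ on $\Ss$. By Lemma~\ref{L:A}, its trace is $A_\ell Y\omega+B_\ell\gS Y$, and its tangential traction is $S_\ell\gS Y$ on both sides.

\medskip
\noindent\textbf{Surface tension.} The capillary force drives no flow when $f=0$, and $H=2-(\Delta_\Ss+2)f$ to first order. Hence $\cC Y=-(\ell-1)(\ell+2)A_\ell Y=-\gamma_\ell Y$.

\medskip
\noindent\textbf{Gravity.} We take $(\theta,\ve)=(1,0)$ in \eqref{eq:weak}. Let $u':=v_1-\tilde f\,(x\cdot\nabla)u_0$ be the derivative of $u$ at fixed $x$, along the family of interfaces given by $\tau f$ at $\tau=0$. It solves the homogeneous Stokes equations on both sides of $\Ss$, and its traces are $u'^\pm=v_1-f\partial_ru_0^\pm$.

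By \eqref{eq:HR} and $\gS^2\omega_3=-\omega_3I$, the tangential block of $Du_0^\pm$ on $\Ss$ is $c\,\omega_3$ times the identity. By incompressibility, $\omega\cdot\partial_ru_0^\pm=-2c\,\omega_3$. The tangential traction of $u_0$ equals $-3\beta c\,\gS\omega_3$ on both sides, see Lemma~\ref{L:A}. It follows that
\begin{align}
\mu^-Du_0^--\mu^+Du_0^+&=(2\beta-1)c\,\omega_3(I-3\omega\otimes\omega),\label{eq:j1}\\
u'^--u'^+&=-\frac{3c(2\beta-1)}{1-\beta}\,f\,\gS\omega_3.\label{eq:j2}
\end{align}
In particular $u'\cdot\omega$ has no jump, and $v_1\cdot\omega=u'\cdot\omega-2c\,\omega_3f$. Since $\Delta_\Ss\omega_3=-2\omega_3$, we deduce from \eqref{eq:LN} that
\begin{equation}\label{eq:GT}
\cG f=\Pi[\cT f+u'\cdot\omega],\qquad\text{where}\quad\cT f:=c\vdiv_\Ss(f\,\gS\omega_3).
\end{equation}

We now differentiate \eqref{eq:weak} for a fixed smooth, compactly supported, solenoidal field $z$. In view of \eqref{eq:j1} and of $(I-3\omega\otimes\omega):Dz=3\vdiv_\Ss z$, we obtain
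\begin{equation}\label{eq:rec1}
\int_{\RR^3\setminus\Ss}2\mu Du':Dz=\int_\Ss f\big(z\cdot e-6(2\beta-1)c\,\omega_3\vdiv_\Ss z\big).
\end{equation}
For solenoidal $z\in\dot\rH^1$, both sides depend only on the trace of $z$. The trace of $w$ is smooth and has zero flux, so it is also the trace of one of the above test fields. Therefore \eqref{eq:rec1} holds for $z=w$. On the other hand, Green's formula for $w$ gives
\begin{equation}\label{eq:rec2}
\int_{\RR^3\setminus\Ss}2\mu Du':Dw=\int_\Ss\big(Y\,u'\cdot\omega+S_\ell\,\gS Y\cdot(u'^--u'^+)\big).
\end{equation}
On $\Ss$ we have
\[
w\cdot e=A_\ell\,\omega_3Y+B_\ell\,\gS\omega_3\cdot\gS Y,\qquad\vdiv_\Ss w=\frac{\ell(\ell+1)(\ell+2-3\beta)}{P_\ell Q_\ell}\,Y.
\]
Combining \eqref{eq:j2}--\eqref{eq:rec2} with \eqref{eq:ABS} and $1/c=3(2+\beta)$, we arrive at
\begin{equation}\label{eq:YG}
\int_\Ss Y\,\cG f=c\int_\Ss f\Big(-\gS\omega_3\cdot\gS Y+\frac{\mathsf a\,\omega_3Y+\mathsf b\,\gS\omega_3\cdot\gS Y}{P_\ell Q_\ell}\Big),
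\end{equation}
where
\begin{align*}
\mathsf a&:=3\ell(\ell+1)\big[(2+\beta)(2\ell+1)-2(2\beta-1)(\ell+2-3\beta)\big],\\
\mathsf b&:=9\big[(2+\beta)(\ell+\beta)-\beta(2\beta-1)(2\ell+1)\big].
\end{align*}
The function $\omega_3Y$ has components of degree $\ell\pm1$ only. Applying $\Delta_\Ss$ to it, we find
\begin{equation}\label{eq:pm}
\gS\omega_3\cdot\gS Y=-\ell\,\Pi_{\ell+1}(\omega_3Y)+(\ell+1)\Pi_{\ell-1}(\omega_3Y).
\end{equation}
Finally, multiplying out gives
\[
\mathsf a-\ell\,\mathsf b=3\ell R_\ell,\qquad\mathsf a+(\ell+1)\mathsf b=3(\ell+1)(3-\beta)P_\ell,\qquad Q_\ell-3(3-\beta)=2(\ell^2-4).
\]
Inserting these identities and \eqref{eq:pm} into \eqref{eq:YG} proves \eqref{eq:CG}.
\end{proof}

The relation $b_2=0$ reflects the invariance of \eqref{eq:STOKES} under translations. We record that
\begin{equation}\label{eq:asy}
a_\ell=c\,\ell\,(1+O(\ell^{-2})),\qquad b_\ell=c\,(\ell+1)(1+O(\ell^{-2})),\qquad\gamma_\ell\geq\gamma_2,\qquad C^{-1}\ell\leq\gamma_\ell\leq C\ell.
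\end{equation}
Here $\gamma_\ell\geq\gamma_2$ holds because each of the three factors of $\gamma_\ell$ increases with $\ell$.

\subsection{The linear problem and local solvability}\label{S33}
The decisive fact is that $a_\ell>0$ and $b_{\ell+1}>0$ for all $\ell\geq2$ and all $\beta$. We may therefore define
\[
\kappa_2:=1,\qquad\kappa_{\ell+1}:=\frac{a_\ell}{b_{\ell+1}}\,\kappa_\ell,\qquad\langle f,g\rangle_*:=\sum_{\ell\geq2}\kappa_\ell(f_\ell,g_\ell),\qquad\Lambda f:=\sum_{\ell\geq2}\ell f_\ell,
\]
where $(\cdot,\cdot)$ is the scalar product of $\rL^2(\Ss)$. We denote by $\|\cdot\|_*$ the norm induced by $\langle\cdot,\cdot\rangle_*$.

\begin{Lemma}\label{L:skew}
The norm $\|\Lambda^k\cdot\|_*$ is equivalent to $\|\cdot\|_{k-1}$ on $\hH^{k-1}$. For $k\geq0$ and $f\in\hH^{k-1/2}$ we have
\begin{equation}\label{eq:skew}
\big|\langle\cG f,\Lambda^{2k}f\rangle_*\big|\leq kc\,\|\Lambda^kf\|_*^2+C_k\|\Lambda^kf\|_*\|\Lambda^{k-1}f\|_*,\qquad\text{with $C_0=0$.}
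\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{eq:asy}, $\kappa_{\ell+1}/\kappa_\ell=\frac{\ell}{\ell+2}(1+O(\ell^{-2}))$. Hence $\ell(\ell+1)\kappa_\ell$ has a positive limit, which is the first claim. Since $\kappa_{\ell+1}b_{\ell+1}=\kappa_\ell a_\ell$, formula \eqref{eq:CG} yields
\[
\langle\cG f,\Lambda^{2k}f\rangle_*=\sum_{\ell\geq2}\kappa_\ell a_\ell\big(\ell^{2k}-(\ell+1)^{2k}\big)(\omega_3f_{\ell+1},f_\ell).
\]
This vanishes for $k=0$. By the recurrence for the associated Legendre functions, $\Pi_\ell\,\omega_3\,\Pi_{\ell+1}$ has norm $(\ell+1)((2\ell+1)(2\ell+3))^{-1/2}=1/2+O(\ell^{-2})$.
With $y_\ell:=\ell^k\kappa_\ell^{1/2}\|f_\ell\|_{\rL^2}$, the sum is thus bounded by $\sum(kc+C_k/\ell)y_\ell y_{\ell+1}$, and \eqref{eq:skew} follows.
\end{proof}

By \eqref{eq:asy} and \eqref{eq:skew}, the form $(f,g)\mapsto-\langle\cL f,\Lambda^{2k}g\rangle_*$ is bounded on $\hH^{k-1/2}$ and satisfies G\r{a}rding's inequality with respect to $\hH^{k-1}$. Lions' theorem \cite[Chapter~3]{LM72} shows that
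\begin{equation}\label{eq:lin}
\frac{\mathrm df}{\mathrm dt}=\cL f+h,\qquad f(0)=f^0\in\hH^{k-1},\qquad h\in\rL^2((0,T),\hH^{k-3/2}),
\end{equation}
has a unique solution in $\rL^2((0,T),\hH^{k-1/2})\cap\rH^1((0,T),\hH^{k-3/2})$, which satisfies the energy identity. We write $e^{t\cL}$ for the associated semigroup and set $\mathsf H(f):=\ve^2\|\Lambda^4f\|_*^2$, so that $\mathsf H(f)$ is comparable to $|f|_3^2$.

\begin{Lemma}\label{L:lin}
For $t\geq0$ we have
\begin{equation}\label{eq:sg}
\|e^{t\cL}f^0\|_{-1}\leq C\|f^0\|_{-1},\qquad\|e^{t\cL}f^0\|_{1/2}\leq Ce^{3\theta ct/2}\|f^0\|_{1/2}.
\end{equation}
Moreover, there is $\eta_0>0$ such that the solutions to \eqref{eq:lin} with $k=4$ satisfy
\begin{align}
\frac12\ddt\|f\|_*^2+\ve\sum_{\ell\geq2}\kappa_\ell\gamma_\ell\|f_\ell\|_{\rL^2}^2&=\langle h,f\rangle_*,\label{eq:low}\\
\ddt\mathsf H(f)+2\gamma_2\mathsf H(f)+\eta_0|f|_{7/2}^2&\leq C|f|_{1/2}^2+C|h|_{5/2}^2.\label{eq:high}
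\end{align}
\end{Lemma}

\begin{proof}
The case $k=0$ of \eqref{eq:skew} gives \eqref{eq:low} and the first bound in \eqref{eq:sg}. For $Y_k(t):=\|\Lambda^ke^{t\cL}f^0\|_*$ we have $Y_k'\leq\theta(kcY_k+C_kY_{k-1})$.
Since $Y_0$ is nonincreasing, $Y_1(t)\leq Ce^{\theta ct}Y_1(0)$. We insert $Y_{1/2}\leq Y_1$ into the inequality for $k=3/2$ and obtain the second bound in \eqref{eq:sg}.
Finally, the energy identity for $k=4$, multiplied by $\ve^2$, yields
\[
\ddt\mathsf H(f)+C^{-1}|f|_{7/2}^2\leq C|f|_3^2+C|h|_{5/2}|f|_{7/2}.
\]
Now \eqref{eq:high} follows from $|f|_3\leq|f|_{1/2}^{1/6}|f|_{7/2}^{5/6}$ and Young's inequality.
\end{proof}

\begin{Lemma}\label{L:loc}
There is $\delta_3>0$ such that, for $f^0\in\hH^3$ with $|f^0|_{1/2,3}\leq\delta_3$, problem \eqref{eq:STOKES} has a unique solution on $[0,1]$. It solves \eqref{eq:EV} and satisfies
\[
\|f\|_\EE:=\sup_{[0,1]}|f|_{1/2,3}+\Big(\int_0^1|f|_{1/2,7/2}^2\,\mathrm dt\Big)^{1/2}\leq C|f^0|_{1/2,3}.
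\]
\end{Lemma}

\begin{proof}
Duhamel's formula, \eqref{eq:sg}, and \eqref{eq:high} show that the solution to \eqref{eq:lin} obeys
\[
\|f\|_\EE\leq C|f^0|_{1/2,3}+C\Big(\int_0^1|h|_{1/2,5/2}^2\,\mathrm dt\Big)^{1/2}.
\]
By \eqref{eq:N1} and \eqref{eq:N3}, the last norm is at most $C\|f\|_\EE^2$ for $h=\cN(f)$, and at most $C(\|f\|_\EE+\|g\|_\EE)\|f-g\|_\EE$ for $h=\cN(f)-\cN(g)$.
The contraction principle thus applies in a small ball whose radius does not depend on $\ve$, and it applies equally on every interval $[0,T]\subset[0,1]$. For small $\delta_3$ the fixed point lies in the ball of half the radius.
The corresponding norm of any other solution on $[0,T]$ depends continuously on $T$. Hence that solution cannot leave the ball and coincides with the fixed point.
\end{proof}

\subsection{Proof of the main results}\label{S34}

\begin{proof}[Proof of Theorem~\ref{T1}]
In this proof constants may also depend on $\vartheta$. Consider a solution with $|f|_{1/2,5/2}<\delta_2/2$, and set $\mathsf D:=|f|_{-1/2,7/2}^2$.
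We multiply \eqref{eq:low} by $2\ve^{-6}$ and use $\gamma_\ell\geq\vartheta+(1-\vartheta/\gamma_2)\gamma_\ell$ together with \eqref{eq:N2}. For some $\eta_1>0$ this gives
\[
\Big(\ddt+2\ve\vartheta\Big)\ve^{-6}\|f\|_*^2+\eta_1|f|_{-1/2}^2\leq CL_\ve|f|_{-1}\mathsf D.
\]
In \eqref{eq:high} we estimate $C|f|_{1/2}^2\leq\frac12\eta_0|f|_{7/2}^2+C'|f|_{-1/2}^2$ and apply \eqref{eq:N1}. We then add the resulting inequality, multiplied by $\alpha:=\eta_1/(2C')$, to the previous one. The functional
\[
\mathsf E:=\ve^{-6}\|f\|_*^2+\alpha\,\mathsf H(f)
\]
is comparable to $|f|_{-1,3}^2$, and for some $\eta_2>0$ it satisfies
\[
\mathsf E'+2\ve\vartheta\,\mathsf E+\eta_2\mathsf D\leq C(L_\ve\mathsf E^{1/2}+\mathsf E)\,\mathsf D.
\]
By assumption, $|f^0|_{-1,3}=\ve^{-3}m_0\leq\delta_0/L_\ve$. If $\delta_0$ is small, the right-hand side is absorbed by $\eta_2\mathsf D$ as long as $\mathsf E\leq2\mathsf E(0)$. By continuity,
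\[
\mathsf E(t)\leq e^{-2\ve\vartheta t}\,\mathsf E(0)
\]
on the whole interval of existence. In particular $|f(t)|_{1/2,3}\leq\delta_3$, so Lemma~\ref{L:loc} can be applied at $t=0,1,2,\ldots$, and (i) follows.
The decay of $\mathsf E$ and \eqref{eq:J} give (ii). Finally, (iii) is a consequence of $\xi'=\theta Ue+V(f)$ and \eqref{eq:V}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We assume $\ve\leq1/2$, so that $\lambda:=\theta c\in[c/2,c]$. We first exhibit the growth in the linear problem, and then pass to the nonlinear one by a bootstrap argument of the type introduced in \cite{GS95}.

\medskip
\noindent\textbf{Linear growth.} Let $\zeta\in\RR^2$ be the stereographic coordinate on $\Ss$ which vanishes at $-e$, so that $|\zeta|=1$ on the equator. Fix a nonzero radial function $\psi\in\rC^\infty_c(\{|\zeta|<1\})$ and set
\[
g_h:=\Delta_\Ss\big[\psi(\zeta/h)\big],\qquad0<h\leq1.
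\]
The function $g_h$ has mean zero and is supported within distance $Ch$ of $-e$. By scaling,
\begin{equation}\label{eq:gh}
\|g_h\|_s\leq Ch^{-1-s}\quad(-2\leq s\leq1),\qquad\|g_h\|_0\geq C^{-1}h^{-1},\qquad\|g_h\|_{\rL^1}\leq C.
\end{equation}
Given $K\geq1$, we define
\[
h(t):=e^{-\lambda t}/K,\qquad g(t):=g_{h(t)},\qquad\phi:=\Pi g(0).
\]
The flow of the vector field $-\lambda\gS\omega_3$ is the dilation $\zeta\mapsto e^{-\lambda t}\zeta$. It is conformal, and in two dimensions the form $\Delta_\Ss\psi\,\mathrm d\omega$ is conformally invariant. Hence $g(t)\,\mathrm d\omega$ is transported by this flow, that is, $\partial_tg=\theta\,\cT g$ with $\cT$ from \eqref{eq:GT}.

By \eqref{eq:pm}, the operator $\Pi\cT$ is given by the second formula in \eqref{eq:CG}, with $a_\ell$ and $b_\ell$ replaced by $c\ell$ and $c(\ell+1)$. In view of \eqref{eq:asy} and $b_2=0$, the difference $\Pi\cT-\cG\Pi$ is bounded from $\rH^{-2}(\Ss)$ to $\hH^{-1}$. Therefore
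\[
\|\partial_t\Pi g-\cL\Pi g\|_{-1}\leq C(\|g\|_{-2}+\ve\|g\|_0)\leq C(h+\ve/h).
\]
Duhamel's formula, the first bound in \eqref{eq:sg}, and $\|g-\Pi g\|_{-1}\leq Ch$ lead to
\[
\|e^{t\cL}\phi-g(t)\|_{-1}\leq C\big(1/K+\ve/h(t)\big),
\]
where $C$ does not depend on $K$.

For $\ve<K^{-2}$, let $t_*:=\lambda^{-1}\ln(1/(K^2\ve))$, so that $h(t_*)=K\ve$, and let $\chi:=(K\ve)^2g(t_*)$. By \eqref{eq:gh} we have $\|\chi\|_1\leq C$ and $(g(t_*),\chi)\geq C^{-1}$.
We now fix $K$ so large that, for some $\eta_3>0$ independent of $\ve$,
\begin{equation}\label{eq:lingrow}
(e^{t_*\cL}\phi,\chi)\geq C^{-1}-C/K\geq\eta_3.
\end{equation}
This also fixes the smooth axisymmetric function $\phi$. From here on, constants may depend on $K$.

\medskip
\noindent\textbf{The nonlinear correction.} Let $f^0:=\delta\ve^3\phi$ and
\[
f_{\rm lin}(t):=e^{t\cL}f^0,\qquad\mathsf m(t):=\delta\,(\ve e^{\lambda t})^{3/2}.
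\]
Then $|f^0|_{1/2,3}\leq C\mathsf m(0)$, and $\mathsf m\leq C\delta$ on $[0,t_*+1]$. By \eqref{eq:sg} and \eqref{eq:high}, there is a constant $C_*$ with $|f_{\rm lin}(t)|_{1/2,3}\leq C_*\mathsf m(t)$ for all $t\geq0$.

Let $k\leq t_*$ be a nonnegative integer. Assume that the solution exists on $[0,k]$ and that
\begin{equation}\label{eq:ind}
|f(j)|_{1/2,3}\leq2C_*\mathsf m(j)\qquad\text{for $j=0,\ldots,k$.}
\end{equation}
This is true for $k=0$. If $\delta$ is small, Lemma~\ref{L:loc} extends the solution to $[0,k+1]$, and together with \eqref{eq:N1} it gives
\[
\Big(\int_j^{j+1}|\cN(f)|_{1/2,5/2}^2\,\mathrm dt\Big)^{1/2}\leq C\mathsf m(j)^2,\qquad j=0,\ldots,k.
\]
The difference $r:=f-f_{\rm lin}$ solves \eqref{eq:lin} with zero initial value and right-hand side $\cN(f)$. As $\mathsf m^2$ grows at the rate $3\lambda$, we infer from \eqref{eq:sg} that
\[
|r(t)|_{1/2}\leq C\sum_{0\leq j\leq t}e^{3\lambda(t-j)/2}\mathsf m(j)^2\leq C\mathsf m(t)^2,\qquad0\leq t\leq k+1.
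\]
Integrating \eqref{eq:high} for $r$, we also get $|r(t)|_3\leq C\mathsf m(t)^2$. The constants do not depend on $k$, so \eqref{eq:ind} holds for $j=k+1$ if $\delta\leq\delta_1$ with $\delta_1$ small. By induction, the solution exists on $[0,t_*]$ and
\[
|f(t_*)|_{1/2,3}\leq C\delta,\qquad|r(t_*)|_{1/2}\leq C\delta^2.
\]

\medskip
\noindent\textbf{Conclusion.} The first of these bounds and \eqref{eq:agm} give $\|f(t_*)\|_\infty\leq C\delta\ve$. The second one and $\|\chi\|_{-1/2}\leq C\ve^{3/2}$ give $|(r(t_*),\chi)|\leq C\delta^2\ve^3$. After decreasing $\delta_1$, we obtain from \eqref{eq:lingrow}
\[
(f(t_*),\chi)\geq\tfrac12\eta_3\,\delta\ve^3.
\]
On the other hand, $\chi$ has mean zero, is supported in a cap of radius $C\ve$, and satisfies $\|\chi\|_{\rL^1}\leq C\ve^2$. Thus $(f(t_*),\chi)\leq C\ve^3\|\gS f(t_*)\|_\infty$, and the proof is complete.
\end{proof}

\appendix
\section{The flow generated by a normal force on the sphere}\label{SA}

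In this section we derive the formulas used in Section~\ref{S32} from Lamb's general solution of the Stokes equations \cite{La32}.

\begin{Lemma}\label{L:A}
Let $Y$ be a spherical harmonic of degree $\ell\geq1$. Let $(w,\pi)\in\dot\rH^1\times\rL^2$ solve the Stokes equations in $\RR^3\setminus\Ss$, with $[w]=0$ and $[T_\mu(w,\pi)]\omega=-Y\omega$.
Then $w=A_\ell Y\omega+B_\ell\gS Y$ on $\Ss$, and the tangential part of $T_\mu(w,\pi)\omega$ is $S_\ell\gS Y$ on both sides, where
\begin{equation}\label{eq:ABS}
A_\ell=\frac{\ell(\ell+1)(2\ell+1)}{P_\ell Q_\ell},\qquad B_\ell=\frac{3(\ell+\beta)}{P_\ell Q_\ell},\qquad S_\ell=-\frac{3\beta(1-\beta)(2\ell+1)}{P_\ell Q_\ell}.
\end{equation}
For $Y=\omega_3$ we have $w=u_0$, and $A_1=U$, $A_1-B_1=c$, $S_1=-3\beta c$.
\end{Lemma}

\begin{proof}
Let $\mathsf h:=r^\ell Y$ with $r=|x|$. The fields $\nabla\mathsf h$ and $(\ell+3)r^2\nabla\mathsf h-2\ell\,\mathsf h\,x$ solve the Stokes equations with viscosity $\mu$, the pressures being $0$ and $2\mu(\ell+1)(2\ell+3)\mathsf h$. They are equal to
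\[
r^{\ell-1}(\ell\,Y\omega+\gS Y)\qquad\text{and}\qquad r^{\ell+1}\big(\ell(\ell+1)Y\omega+(\ell+3)\gS Y\big).
\]
In the linear combination with trace $AY\omega+B\gS Y$, the second field has the coefficient $(\ell B-A)/(2\ell)$. The traction of this combination on $\Ss$ is
\[
\mu\Big(\frac{2\ell^2+\ell+3}{\ell}A-3(\ell+1)B\Big)Y\omega+\mu\Big((2\ell+1)B-\frac3\ell A\Big)\gS Y.
\]
This describes the flow in $\BB$, with $\mu=\beta$. The decaying exterior flow is obtained on replacing $\ell$ by $-\ell-1$ and taking $\mu=1-\beta$. The tangential and the normal jump conditions therefore read
\[
(2\ell+1)B=\frac{3(\ell+\beta)}{\ell(\ell+1)}A,\qquad\frac{2\ell^3+3\ell^2+4\ell+3\beta}{\ell(\ell+1)}A-3(\ell+\beta)B=1.
\]
Since $(2\ell+1)(2\ell^3+3\ell^2+4\ell+3\beta)-9(\ell+\beta)^2=P_\ell Q_\ell$, we obtain \eqref{eq:ABS}.
For solenoidal $z$ we have $\int_\BB z\cdot e=\int_\Ss\omega_3\,z\cdot\omega$, so $w=u_0$ when $Y=\omega_3$. As $e=\omega_3\omega+\gS\omega_3$, this also proves \eqref{eq:HR}.
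\end{proof}

\section{Estimates for the nonlinearity}\label{SB}

\begin{proof}[Proof of Proposition~\ref{P:N}]
We allow $f$ to be complex-valued with $\sx<\delta_2$, and we use the notation of \eqref{eq:LN}. Let $k:=\rho^2-1$, so that $\nu-\omega=k\omega-\frac12\gS k$. The product estimate
\begin{equation}\label{eq:prod}
\|FG\|_s\leq C(\|F\|_\infty\|G\|_s+\|F\|_s\|G\|_\infty),\qquad s\geq0,
\end{equation}
and the binomial series show that $\|k\|_s+\|\rho-1\|_s\leq C\|f\|_s$ for $0\leq s\leq7/2$, if $\delta_2$ is small enough.

\medskip
\noindent\textbf{The estimate \eqref{eq:N1}.} From \eqref{eq:agm}, \eqref{eq:reg}, and \eqref{eq:FT} we get $|v_2|_{1/2,5/2}\leq C\sx\sy$. Moreover, \eqref{eq:agm}, \eqref{eq:FT}, and \eqref{eq:V} give
\[
|b|_{1/2,3/2}\leq C\sx,\qquad|b|_{1/2,5/2}\leq C\sy,\qquad\|b\|_\infty\leq C\ve\sx,
\]
while $\|\nu-\omega\|_\infty\leq C\sx$ and $|\nu-\omega|_{1/2,5/2}\leq C\ve^{-1}\sy$. Hence \eqref{eq:prod} yields $|(\nu-\omega)\cdot b|_{1/2,5/2}\leq C\sx\sy$, and \eqref{eq:N1} follows.

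\medskip
\noindent\textbf{The estimate \eqref{eq:N3}.} The map $\cN$ is holomorphic. Let $f,g\neq0$ with $\sx<\delta_2/2$. We apply Cauchy's estimate and \eqref{eq:N1} to $\tau\mapsto\cN(f+\tau g)$ on the disc of radius $\min\{\sx/|g|_{1/2,5/2},\,\sy/|g|_{1/2,7/2}\}$. This gives
\[
|\partial\cN(f)g|_{1/2,5/2}\leq C(\sx\,|g|_{1/2,7/2}+\sy\,|g|_{1/2,5/2}),
\]
and \eqref{eq:N3} is obtained by integration along a segment.

\medskip
\noindent\textbf{The estimate \eqref{eq:N2}.} The part of $\cN(f)$ with degrees $\ell>1/\ve$ has $|\cdot|_{-1}$-norm at most $|\cN(f)|_{1/2}\leq C\sx\sy$. For the remaining part we argue by duality. Let $\varphi\in\hH^1$ contain only degrees in a dyadic block $[2^j,2^{j+1})$. We claim that
\begin{equation}\label{eq:block}
|(\cN(f),\varphi)|\leq C\ve^3\sx^2\|\varphi\|_1.
\end{equation}
There are at most $CL_\ve^2$ blocks below $1/\ve$, so \eqref{eq:N2} follows from \eqref{eq:block} by the Cauchy--Schwarz inequality.

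Let $\Psi$ be harmonic in $\BB$ with $\partial_r\Psi=\varphi$ on $\Ss$. Then
\[
\int_\Ss\varphi\,z\cdot\omega=\int_\BB\nabla\Psi\cdot\nabla(z\cdot x),\qquad\|\nabla\Psi\|_{\rH^i(\BB)}\leq C\|\varphi\|_{i-1/2}.
\]
The flow $(w,\pi)$ generated by the force $\varphi\omega$ is therefore of the form \eqref{eq:S}. By \eqref{eq:reg} and Agmon's inequality on both sides of $\Ss$,
\[
\|(w,\nabla w,\pi)\|_\infty+\|\varphi\|_\infty\leq C\|\varphi\|_{1/2}^{1/2}\|\varphi\|_{3/2}^{1/2}\leq C\|\varphi\|_1.
\]
Write $\cR=(F,h,d)$. We test the equation for $w$ with $v_2$, and the equation for $v_2$ with $w$. In view of \eqref{eq:FT}, this gives
\[
\Big|\int_\Ss\varphi\,v_2\cdot\omega\Big|=\Big|\int_{\RR^3}(F:\nabla w+h\cdot w-\pi d)\Big|\leq C\|\cR\|_{\rL^1}\|\varphi\|_1\leq C\ve^3\sx^2\|\varphi\|_1.
\]
For the other term in \eqref{eq:LN} we use the fractional Leibniz rule and the embeddings $\rH^1(\Ss)\subset\rH^{1/2,4}(\Ss)$ and $\rH^{1/2}(\Ss)\subset\rL^4(\Ss)$. They yield $\|\varphi b\|_{1/2}\leq C(\|\varphi\|_\infty+\|\varphi\|_1)\|b\|_{1/2}$, and consequently
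\[
\Big|\int_\Ss\varphi\,(\nu-\omega)\cdot b\Big|\leq\|\nu-\omega\|_{-1/2}\|\varphi b\|_{1/2}\leq C\|k\|_{1/2}\|b\|_{1/2}\|\varphi\|_1\leq C\ve^3\sx^2\|\varphi\|_1.
\]
This proves \eqref{eq:block}.
\end{proof}

\end{document}
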